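\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{as}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Rd}{{\mathbb R^d}}
\newcommand{\grad}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}

\begin{document}

\title[A Kinetic Limit for the Aggregation Equation]{A Kinetic Limit for Sticky Particles and the Newtonian Aggregation Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

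\begin{abstract}
We study the particle method for the aggregation equation with Newtonian attraction, with no regularization and with particles that merge on contact. In every dimension $d\ge2$, we show that this system carries Lebesgue measure through its collisions according to an exact formula, that of the additive coalescent. For independent initial positions, $d\le4$, and any time before blowup, we deduce that the law of the whole configuration of clusters is dominated by an explicit Poisson process, up to a power of the number of particles and a negligible event. Consequently, the clusters obey Smoluchowski's coagulation equation with additive kernel, transported by the aggregation flow. Their sizes follow a Borel distribution which becomes critical exactly at the blowup time. In all higher dimensions we obtain the same limit under a concavity condition, which holds until blowup for radial log-concave data.
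\end{abstract}

\maketitle

\section{Introduction}

The aggregation equation with Newtonian attraction models a population whose members drift toward one another without inertia,
\begin{align}\label{agg}
\begin{cases}
\rho_t+\grad\cdot(v\rho)=0\ ,\qquad v=-\grad K*\rho\ ,\qquad \grad K(x)=\dfrac{x}{|\mathbb S^{d-1}|\,|x|^d}\ ,\\
\rho(x,0)=\rho_0(x)\ .
\end{cases}
\end{align}
It is the Keller--Segel model with the diffusion removed, and it is also a high field limit of a self-gravitating gas. A smooth solution lives until the time $T^*=1/\|\rho_0\|_{L^\infty}$, when its density becomes infinite \cite{NPS,BLL}.

The natural discretization of (\ref{agg}) is a system of $N$ attracting point masses, and its main difficulty is that they collide. Craig and Bertozzi \cite{CB} prevented this by mollifying the kernel on a scale larger than the spacing of the initial grid, and they proved that the resulting blob method converges at high order. Without a mollifier, and with random initial positions, collisions are a leading order effect, since a particle falls into its nearest neighbor in a time of order one. One would like to know whether (\ref{agg}) survives these collisions, and what the particle system looks like after a positive fraction of it has collided.

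Most of the theory of mean field limits concerns systems that do not collide. Hauray \cite{Ha} and Carrillo, Choi, and Hauray \cite{CCH} treated kernels less singular than the Newtonian potential, and Serfaty \cite{Se} treated Newtonian repulsion. Bresch, Jabin, and Wang \cite{BJW} treated logarithmic attraction with noise. Merging particles are well understood for semiconvex kernels \cite{CDFLS}. The closest result to ours is due to Nguyen and Serfaty \cite{NS}. For well prepared data and Coulomb singularities of either sign, they proved convergence through collisions when $d\le2$. When $d\ge3$, they proved convergence on a short time interval, free of collisions, for particles initially separated by a multiple of $N^{-1/d}$. Independent samples are not separated in this way.

In this paper, we determine the microscopic state of the particle system up to the blowup time. In Section \ref{method}, we define the sticky particle method and compute, in every dimension $d\ge2$, the exact volume of the set of initial positions that leads to a given configuration of clusters. In Section \ref{convergence}, we prove that for independent initial positions the number density of clusters of $n$ particles converges to
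\begin{align}\label{borel}
c_n(X^t(\alpha),t)=\rho_0(\alpha)\,\frac{(n\theta)^{n-1}e^{-n\theta}}{n!}\ ,\qquad \theta=t\rho_0(\alpha)\ ,
\end{align}
where $X^t$ is the flow of $v$. The fraction in (\ref{borel}) is the Borel distribution, that is, the law of the total progeny of a branching process with Poisson offspring of mean $\theta$. Blowup of (\ref{agg}) is therefore the critical point $\theta=1$ of this process. The densities $c_n$ solve Smoluchowski's equation with additive kernel, and $\sum_n nc_n=\rho$ recovers the mean field limit. For $d\le4$, our result covers general smooth positive data and bounds the entire $N$ particle law by a Poisson law (Theorem \ref{main}). For $d\ge5$, we require a concavity condition (Theorem \ref{concave}), and we do not settle the case of general data. In Section \ref{conclusion}, we discuss what remains open.

Our volume formula is inspired by gravitational allocation \cite{NSV,CPPR}, where Liouville's theorem and Gauss's law determine the volume of the basin of a fixed star. Here all of the stars move, and we apply these two principles in configuration space. Our comparison with a reference law follows the relative entropy method of Jabin and Wang \cite{JW}, and it produces the same type of quadratic error term. There are two differences. The reference law must describe clusters as well as positions, and for $d\ge3$ the error term has no exponential moments. We absorb its singular part into a functional that increases under short range attraction. The exchange argument we use to analyze this functional is familiar from $k$-means clustering \cite{Hart}.

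The additive coalescent has been connected with gravitation before. It arises in one dimensional sticky gases, where the order of the particles makes exact computations possible \cite{MP,Gi,Be}, and the Borel law appears in the Press--Schechter model of gravitational clustering \cite{Sh}. See \cite{Al} for the explicit solutions of Smoluchowski's equation. We are not aware of an earlier derivation of these laws from Newtonian attraction between particles in more than one dimension.

\section{Sticky Particle Method}\label{method}

Throughout, $d\ge2$ and $\rho_0$ is a probability density. Let $X^t$ be the flow of $v$, with inverse $X^{-t}$. Since $\grad\cdot v=-\rho$, the density satisfies $D\rho/Dt=\rho^2$ along trajectories. Hence, for $t<T^*$,
\begin{align}\label{lagr}
\det\grad X^t(\alpha)=1-t\rho_0(\alpha)\ ,\qquad \rho=\frac{c}{1-tc}\ ,\qquad c(x,t):=\rho_0(X^{-t}(x))\ .
\end{align}

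\subsection{Definition of sticky particle method}
We set $\grad K(0)=0$.

\begin{definition}[sticky particles]\label{sticky}
A sticky particle solution is a family of continuous paths $x_1,\dots,x_N:[0,\infty)\to\Rd$ such that two paths which meet coincide from then on and, at all but finitely many times,
\[ \frac{d}{dt}x_i=-\frac1N\sum_{j=1}^N\grad K(x_i-x_j)\ . \]
\end{definition}

\begin{lemma}[well-posedness]\label{wp}
Every initial configuration gives rise to exactly one sticky particle solution.
\end{lemma}

The proof is in Section \ref{wp proof}. A \emph{cluster} is a maximal set of particles at the same position. The clusters at time $t$ form a partition $\pi_t$ of $\{1,\dots,N\}$, and we write $Y_t=(y_B)_{B\in\pi_t}$ for their positions.

\subsection{Conserved quantities}
The method conserves mass and center of mass. Since $K$ is harmonic away from the origin, it also conserves volume in configuration space between collisions. The next theorem describes what becomes of this volume at collisions. It uses Abel's identity
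\begin{align}\label{abel}
\frac12\sum_{j=1}^{n-1}\binom nj j^{j-1}(n-j)^{n-j-1}=(n-1)n^{n-2}\ ,
\end{align}
both sides of which count labeled trees on $n$ vertices with a marked edge.

\begin{theorem}[volume formula]\label{volume}
For every partition $\pi$, every $t>0$, and every Borel set $E\subseteq(\Rd)^\pi$, the set of initial positions in $(\Rd)^N$ for which $\pi_t=\pi$ and $Y_t\in E$ has Lebesgue measure $w_t(\pi)|E|$, where
\[ w_t(\pi)=\prod_{B\in\pi}\left(\frac{|B|\,t}{N}\right)^{|B|-1}\ . \]
\end{theorem}

\begin{proof}
We give the initial positions Lebesgue measure. Fix $\pi$, set $M_B=|B|/N$, and let $\Omega\subseteq(\Rd)^\pi$ be the set where the $y_B$ are distinct. While $\pi_t=\pi$, the point $Y_t$ follows the vector field
\[ b_B(Y)=-\sum_{B'\ne B}M_{B'}\grad K(y_B-y_{B'})\ , \]
which is smooth and divergence free on $\Omega$ and locally integrable on $(\Rd)^\pi$. Its backward flow never leaves $\Omega$. Indeed, backward in time the energy $\sum_{B\ne B'}M_BM_{B'}K(y_B-y_{B'})$ increases. The derivative of $\sum M_B|y_B|^2$ is a multiple of this energy if $d\ge3$ and is constant if $d=2$. So on finite time intervals the positions stay bounded and, since $K(x)\to-\infty$ as $x\to0$, they stay apart.

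We prove the following by induction on $N-|\pi|$.
\begin{enumerate}[(a)]
\item Unless $\pi$ consists of singletons, the time and position at which trajectories enter the state $\pi$ are distributed as $\frac{d}{dt}w_t(\pi)\,dt\,dY$.
\item At time $t$, trajectories in the state $\pi$ have constant density $w_t(\pi)$.
\item The time and position at which trajectories leave the state $\pi$ are distributed as $w_t(\pi)\sum_{\{B,B'\}}(M_B+M_{B'})\,\delta(y_B-y_{B'})\,dt\,dY$.
\end{enumerate}
Statement (b) follows from (a), or from the initial condition in the case of singletons, because the flow preserves volume and maps onto $\Omega$.

To deduce (c), fix $\zeta\in C_c^\infty((0,\infty)\times(\Rd)^\pi)$ and a smooth nondecreasing $\chi$ that vanishes on $[0,1/2]$ and equals $1$ on $[1,\infty)$. Let $\chi_\eta(Y)=\prod_{\{B,B'\}}\chi(|y_B-y_{B'}|/\eta)$. A trajectory that enters at time $s$ and leaves at time $\tau\le\infty$ satisfies
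\[ \zeta(\tau,Y_\tau)=[\zeta(1-\chi_\eta)](s,Y_s)+\int_s^\tau\big[(1-\chi_\eta)(\partial_t+b\cdot\grad)\zeta-\zeta\,b\cdot\grad\chi_\eta\big]\,dt\ , \]
where the left side is zero if $\tau=\infty$. We integrate over trajectories and let $\eta\to0$. By (a), (b), and dominated convergence, the terms containing $1-\chi_\eta$ vanish in the limit. In $-b\cdot\grad\chi_\eta$, the attraction between $B$ and $B'$, acting on the factor of $\chi_\eta$ that belongs to this pair, contributes
\[ \frac{M_B+M_{B'}}{|\mathbb S^{d-1}|\,|y_B-y_{B'}|^{d-1}}\ \frac1\eta\,\chi'\!\left(\frac{|y_B-y_{B'}|}{\eta}\right) \]
times the remaining factors. This converges weakly to $(M_B+M_{B'})\delta(y_B-y_{B'})$. The force of a third cluster on the pair is locally integrable in the position of that cluster, so it contributes $O(\eta^{-1}\eta^d)$. This proves (c).

Finally, suppose (c) holds for all partitions with more blocks than $\pi$. Then almost every trajectory that enters $\pi$ does so by a single merger of two clusters, and the entrance density is
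\[ \sum_{B\in\pi}\frac{|B|}N\sum_{\pi'}w_t(\pi')\ , \]
where $\pi'$ ranges over the partitions obtained by splitting $B$ in two. By (\ref{abel}), this equals $\frac d{dt}w_t(\pi)$, which proves (a).
\end{proof}

\section{Convergence to the coagulation equation}\label{convergence}

From now on, the initial positions are independent with density $\rho_0$. We write $\PP$ for their law and $\EE$ for the expectation.

\begin{as}[exact solution]\label{exact}
We have $\rho_0=e^{-U}$, where $U$ is smooth, its derivatives of every order $k\ge2$ are bounded, and $U$ grows at least linearly at infinity. For some $T<T^*$, $\rho$ is a solution of (\ref{agg}) that is continuously differentiable from $[0,T]$ into the Schwartz class.
\end{as}

Every $T<T^*$ is admissible. The solution continues as long as it is bounded \cite{NPS,BLL}, and higher derivatives and moments are propagated as for the Euler equations \cite{MB}. Below, $C$ denotes a constant depending only on $d$, $\rho_0$, and $T$, unless we say otherwise.

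With $c$ as in (\ref{lagr}), define
\[ z=ce^{-tc}\ ,\qquad c_n=\frac{(nt)^{n-1}}{n!}\,z^n\ ,\quad n\ge1\ . \]
This agrees with (\ref{borel}). We prove the following lemma in Section \ref{profile proof}.

\begin{lemma}[limiting densities]\label{profile}
The following hold on $[0,T]$.
\begin{enumerate}[(a)]
\item $\sum_nc_n=c$, $\ \sum_nnc_n=\rho$, and $\int c\,dx=1-t\|\rho_0\|_{L^2}^2$.
\item There is $\kappa>0$ such that $c_n\le C\rho e^{-3\kappa n}$.
\item $C_1:=\sup_t\|D^2\log z\|_{L^\infty}<\infty$.
\item The $c_n$ solve Smoluchowski's equation with additive kernel,
\[ \partial_tc_n+\grad\cdot(vc_n)=\frac12\sum_{j+k=n}(j+k)c_jc_k-c_n\sum_{k\ge1}(n+k)c_k\ . \]
\item If $U$ is radial and convex, then $\log z(\cdot,t)$ is concave for all $t\le T$. If $U$ is uniformly convex, the same holds on some interval $[0,T_0]$, $T_0>0$.
\end{enumerate}
\end{lemma}

We record the positions and sizes of the clusters in the point measure
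\[ \xi_t=\sum_{B\in\pi_t}\delta_{(y_B,|B|)}\qquad\text{on }\Rd\times\mathbb N\ . \]
Let $\QQ_t$ be the law of the Poisson process on $\Rd\times\mathbb N$ with intensity $\Pi_t(dx,n)=Nc_n(x,t)\,dx$. Our main theorem compares the law of $\xi_t$ with $\QQ_t$.

\begin{theorem}\label{main}
Suppose $2\le d\le4$ and Assumption \ref{exact} holds. For every $a>0$ there is $C_a$ such that, for all large $N$, all $t\in[0,T]$, and every measurable set $E$ of configurations,
\[ \PP(\xi_t\in E)\le N^{C_a}\,\QQ_t(E)+N^{-a}\ . \]
\end{theorem}

Thus any property of the Poisson process, at any spatial scale, passes to the particle system if it fails with small enough polynomial probability. The following is an example.

\begin{corollary}\label{rate}
Under the hypotheses of Theorem \ref{main}, fix $a>0$, $t\le T$, and a measurable $f$ with $|f(x,n)|\le n$. For large $N$, with probability at least $1-N^{-a}$, no cluster has more than $C_a'\log N$ particles, and
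\begin{align}\label{lln}
\left|\frac1N\sum_{B\in\pi_t}f(y_B,|B|)-\sum_n\int f(x,n)c_n(x,t)\,dx\right|\le C_a'\sqrt{\frac{\log N}N}\ .
\end{align}
\end{corollary}

\begin{proof}
By Lemma \ref{profile} (b), for $|\lambda|\le\kappa$,
\begin{align}\label{mgf}
\log\EE_{\QQ_t}e^{\lambda\la\xi-\Pi_t,f\ra}=\int(e^{\lambda f}-1-\lambda f)\,d\Pi_t\le C\lambda^2N\ .
\end{align}
Hence $\QQ_t(|\la\xi-\Pi_t,f\ra|>Ns)\le2e^{-Ns^2/C}$ for $0<s\le1$. Also, the expected number of clusters of size greater than $n$ is at most $CNe^{-\kappa n}$. Now apply Theorem \ref{main} with $a+1$ in place of $a$.
\end{proof}

\begin{remark}[mass and number]
Taking $f(x,n)=n\phi(x)$ shows that the empirical measure of the particles converges to $\rho$. Taking $f=1$ shows that $Nt\|\rho_0\|_{L^2}^2+O(\sqrt{N\log N})$ collisions occur by time $t$.
\end{remark}

Our second theorem has no upper bound on the dimension.

\begin{theorem}\label{concave}
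Suppose $d\ge3$, Assumption \ref{exact} holds, and $\log z(\cdot,t)$ is concave for all $t\le T$. Then, for every $t\le T$ and every measurable $f$ with $|f(x,n)|\le n$, the left side of (\ref{lln}) tends to zero in probability. In particular, this holds for all $t<T^*$ when $U$ is radial and convex.
\end{theorem}

Both theorems rest on the following consequence of the volume formula. For a finite configuration $\xi=\sum_k\delta_{(y_k,n_k)}$, let $|\xi|=\sum_k n_k$, $\mu=\frac1N\sum_k n_k\delta_{y_k}$, and $\nu=\mu-\rho(t)$. Define
\[ \varphi_t(x,y)=\big(\grad\log z(x,t)-\grad\log z(y,t)\big)\cdot\grad K(x-y)\ ,\qquad H_t(\xi)=\frac N2\iint\varphi_t\,d\nu\,d\nu\ . \]
The kernel $\varphi_t$ is symmetric and vanishes on the diagonal. Off the diagonal,
\begin{align}\label{phi bound}
|\varphi_t(x,y)|\le C_1\,(x-y)\cdot\grad K(x-y)\le C|x-y|^{2-d}\ .
\end{align}

\begin{proposition}[comparison]\label{comparison}
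Let $d\ge2$ and
\[ \Lambda_t=\sum_{i=1}^N\big[\log\rho_0(x_i(0))-\log z(x_i(t),t)\big]-Nt\|\rho_0\|_{L^2}^2\ . \]
Then $\Lambda_t$ is continuous, $\Lambda_0=0$, and $\frac d{dt}\Lambda_t=H_t(\xi_t)$ between collisions. For all measurable $F\ge0$,
\begin{align}\label{compare}
\EE\big[e^{-\Lambda_t}F(\xi_t)\big]\le e\sqrt N\ \EE_{\QQ_t}\big[F(\xi)1_{|\xi|=N}\big]\ .
\end{align}
\end{proposition}

In particular, for every $\lambda$,
\begin{align}\label{transfer}
\PP(\xi_t\in E)\le\PP(\Lambda_t>\lambda)+e\sqrt N\,e^\lambda\,\QQ_t(E)\ ,
\end{align}
so our task is to bound $\Lambda_t$ from above.

For Theorem \ref{main}, we control the close pairs in $H_t$ by sorting the particles into small groups. Let $\epsilon>0$ be a constant, to be chosen in Proposition \ref{consistency}, and let
\begin{align}\label{parameters}
\log N\le u\le(\log N)^{3/2}\ ,\qquad r=(\epsilon u)^{1/2}N^{-2/d}\ ,\qquad n_*=\lceil(\log N)^2\rceil\ .
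\end{align}
Define $\beta$ on the nonnegative integers by $\beta(0)=\beta(1)=0$ and
\[ \beta''(n):=\beta(n+1)-2\beta(n)+\beta(n-1)=\begin{cases}n^4&\text{if }1\le n\le n_*\ ,\\ n^{-2}&\text{if }n>n_*\ .\end{cases} \]
Then $0\le\beta(n)-\beta(n-1)\le2\min(n,n_*)^5$. Given a finite configuration $\xi$, list its particles as $x_1,\dots,x_{|\xi|}$, with repetition, and set
\[ V_u(\xi)=\max_{\mathcal P}\sum_{G\in\mathcal P}\Big(r^2\beta(|G|)-\sum_{i\in G}|x_i-\bar x_G|^2\Big)\ge0\ . \]
Here $\mathcal P$ ranges over all partitions of the particles, and $\bar x_G$ is the center of mass of $G$. We call the blocks of a maximizing partition \emph{groups}. For such a partition, define the internal virial and the tidal error
\begin{align*}
S&=\frac1N\sum_G\sum_{i,j\in G}(x_i-x_j)\cdot\grad K(x_i-x_j)\ ,\\
\cE&=\frac2N\sum_G\sum_{j\notin G}\Big|\sum_{i\in G}(x_i-\bar x_G)\cdot\grad K(x_i-x_j)\Big|\ .
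\end{align*}
Let $\cR_{t,u}(\xi)$ be the largest value of $(H_t(\xi)-C_1S+C_1\cE)_+$ over maximizing partitions.

The next two propositions assume $2\le d\le4$ and $N$ large. The first concerns only the dynamics, and the second concerns only the Poisson process.

\begin{proposition}[stability]\label{stability}
We have $\cR_{t,u}(\xi)\le N^{20}$ whenever $|\xi|=N$. If $u(t)$ is smooth, nondecreasing, and in the range (\ref{parameters}), then every sticky particle solution satisfies
\[ \Lambda_t\le C_1V_{u(t)}(\xi_t)+\int_0^t\cR_{s,u(s)}(\xi_s)\,ds\ ,\qquad 0\le t\le T\ . \]
\end{proposition}

\begin{proposition}[consistency]\label{consistency}
There are $\epsilon,C_2>0$ such that, for all $t\le T$ and all $u$ in the range (\ref{parameters}),
\[ \EE_{\QQ_t}e^{2C_1V_u}\le e^u\ ,\qquad \QQ_t\big(\cR_{t,u}>C_2u,\ |\xi|=N\big)\le Ce^{-4u}\ . \]
\end{proposition}

We first deduce the two theorems from these propositions.

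\begin{proof}[Proof of Theorem \ref{main}]
Fix $h\ge1$ and let $u(t)=he^{C_2t}\log N$, which is in the range (\ref{parameters}) for large $N$. Abbreviate $V_t=V_{u(t)}(\xi_t)$ and $\cR_t=\cR_{t,u(t)}(\xi_t)$. Let $\tau$ be the first time $t\le T$ at which $\int_0^t\cR_s\,ds=u(t)$, with $\tau=\infty$ if there is none.

On $\{t<\tau\}$, Proposition \ref{stability} gives $1\le e^{u(t)+C_1V_t-\Lambda_t}$. By (\ref{compare}), the Cauchy--Schwarz inequality, and Proposition \ref{consistency},
\[ \PP\big(t<\tau,\ \cR_t>C_2u(t)\big)\le C\sqrt N\,e^{u(t)}e^{u(t)/2}e^{-2u(t)}\le CN^{(1-h)/2}\ . \]
Since $\int_0^tC_2u(s)\,ds=u(t)-u(0)$, the event $\{\tau\le T\}$ implies
\[ \int_0^T\cR_s\,1_{\{s<\tau,\ \cR_s>C_2u(s)\}}\,ds\ge u(0)\ge1\ . \]
Taking expectations and using $\cR_s\le N^{20}$, we obtain $\PP(\tau\le T)\le CN^{21-h/2}$. In the same way,
\[ \PP\big(t<\tau,\ C_1V_t>3u(t)\big)\le e\sqrt N\,e^{u(t)}e^{-3u(t)}\,\EE_{\QQ_t}e^{2C_1V_{u(t)}}\le eN^{1/2-h}\ . \]
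Outside these two events, $\Lambda_t\le4u(T)$. Choosing $h=2a+44$ and applying (\ref{transfer}) with $\lambda=4u(T)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{concave}]
By concavity, $\varphi_t\le0$. Given a finite partition $\cD$ of $\Rd$, let $\bar\varphi_t$ be the function equal to $\sup_{D\times D'}\varphi_t$ on each product of cells $D\times D'$. Then $\varphi_t\le\bar\varphi_t\le0$. For any $\eta>0$, we can choose $\cD$ so that
\[ \sup_{x,\ t\le T}\int(\bar\varphi_t-\varphi_t)(x,y)\rho(y,t)\,dy\le\eta\ . \]
Indeed, by (\ref{phi bound}) and $d\ge3$, the contribution is uniformly small when $x$ or $y$ lies outside a large cube, or when $|x-y|$ is small. Elsewhere the functions $\varphi_t$ are uniformly equicontinuous, so it suffices to subdivide the cube finely and take its complement as the last cell.

Let $\omega=\sum_{D}1_D\,\nu(D)/\rho(D)$, so that $\omega\ge-1$, and let
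\[ J=\int\min(\omega^2,|\omega|)\,\rho\,dx\ . \]
Note that $J\le2$ when $|\xi|=N$. Since $\bar\varphi_t-\varphi_t\ge0$ and $\bar\varphi_t\le0$, for such $\xi$ we have
\[ \iint\varphi_t\,d\nu\,d\nu\le\iint\bar\varphi_t\,d\nu\,d\nu+2\eta\le2\iint|\varphi_t|\,\omega_+(x)\,\omega_-(y)\,\rho(x)\rho(y)\,dx\,dy+2\eta\ . \]
As $\omega_-\le1$, we have $\omega_+(x)\omega_-(y)\le\min(\omega_+^2,\omega_+)(x)+\omega_-^2(y)$. Moreover, $\sup_x\int|\varphi_t|\rho\,dy\le C$. Writing $J_t$ for the value of $J$ at $\xi_t$, we conclude that
\[ \Lambda_t\le\bar\Lambda_t:=N\int_0^t(CJ_s+\eta)\,ds\ , \]
where $C$ does not depend on $\cD$.

Next, as in (\ref{mgf}), there is $\lambda>0$, independent of $\cD$, such that
\[ \EE_{\QQ_t}\exp\Big(\lambda N\Big[\la\nu,\phi\ra-\frac12\int\phi^2\rho\Big]\Big)\le1\qquad\text{whenever }|\phi|\le1\ . \]
For $\phi=\min(\omega,1)$, the expression in brackets is at least $J/2$. When $|\xi|=N$, rounding the values of $\phi$ to multiples of $1/N$ changes the exponent by at most $C$. Summing over the $(2N+1)^{|\cD|}$ rounded functions and using (\ref{compare}) gives
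\[ \EE\,e^{\lambda NJ_t/2-\bar\Lambda_t}\le C\sqrt N\,(2N+1)^{|\cD|}\ . \]
By Jensen's inequality, $\EE J_t\le C\int_0^t\EE J_s\,ds+C\eta+o(1)$, uniformly in $t$. Gronwall's inequality then gives $\EE\bar\Lambda_t\le N(C\eta+o(1))$. Since $\eta$ was arbitrary, $(\Lambda_t)_+/N\to0$ in probability.

By (\ref{mgf}), the event that the left side of (\ref{lln}) exceeds a fixed $s\in(0,1]$ has $\QQ_t$-probability at most $2e^{-Ns^2/C}$. The result now follows from (\ref{transfer}). The last assertion is Lemma \ref{profile} (e).
\end{proof}

\subsection{Comparison}

\begin{proof}[Proof of Proposition \ref{comparison}]
Since $c$ is constant along the flow of $v$, we have $(\partial_t+v\cdot\grad)\log z=-c$. Also, $\frac d{dt}x_i-v(x_i)=-\grad K*\nu(x_i)$ and $\|\rho_0\|_{L^2}^2=\int c\rho$. Therefore
\[ \frac1N\frac d{dt}\Lambda_t=\la\nu,c\ra+\la\mu,\grad\log z\cdot\grad K*\nu\ra\ . \]
By (\ref{lagr}), $\rho\grad\log z=\grad c$, so integration by parts gives
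\[ \la\rho,\grad\log z\cdot\grad K*\nu\ra=-\la\nu,c\ra\ . \]
Hence $\frac d{dt}\Lambda_t=N\la\nu,\grad\log z\cdot\grad K*\nu\ra$. This equals $H_t(\xi_t)$ because $\grad K$ is odd.

For (\ref{compare}), note that $e^{-\Lambda_t}$ cancels the density of the initial positions. By Theorem \ref{volume},
\[ \EE\big[e^{-\Lambda_t}F(\xi_t)\big]=e^{Nt\|\rho_0\|_{L^2}^2}\sum_\pi w_t(\pi)\int F\prod_{B\in\pi}z(y_B,t)^{|B|}\,dY\ . \]
There are $N!/\prod_j n_j!$ ordered partitions with block sizes $n_1,\dots,n_k$. So the sum over $\pi$ equals
\[ \frac{N!}{N^N}\sum_k\frac1{k!}\sum_{n_1+\dots+n_k=N}\int F\prod_{j=1}^kNc_{n_j}(y_j,t)\,dy_j=\frac{N!}{N^N}\,e^{N\int c}\ \EE_{\QQ_t}\big[F1_{|\xi|=N}\big]\ . \]
We conclude by Lemma \ref{profile} (a) and the bound $N!\le eN^{N+1/2}e^{-N}$.
\end{proof}

\subsection{Stability}

Groups are small and well separated, and larger groups are surrounded by wider gaps.

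\begin{lemma}[geometry of groups]\label{groups}
Let $G\ne G'$ be groups, $i\in G$, $j\in G'$, and $n=\max(|G|,|G'|)$.
\begin{enumerate}[(a)]
\item $|x_i-\bar x_G|^2\le2r^2\min(|G|,n_*)^5$.
\item If $n\le n_*$, then $|x_i-x_j|\ge rn^{3/2}/8$. If $n\le N$, then $|x_i-x_j|\ge N^{-4}$.
\item $\big|\sum_{k\in G}(x_k-\bar x_G)\cdot\grad K(x_k-x_j)\big|\le Cr^2|G|\min(|G|,n_*)^5\,\mathrm{dist}(x_j,G)^{-d}$.
\end{enumerate}
In particular, when $|\xi|=N$, each cluster lies in a single group.
\end{lemma}

\begin{proof}
The center of mass minimizes the sum of squared distances. So when we modify a partition, keeping the old centers gives a lower bound for its new value. Making $i$ a singleton cannot increase the value, which yields
\[ |x_i-\bar x_G|^2\le r^2\big(\beta(|G|)-\beta(|G|-1)\big)\ . \]
This proves (a). Neither can moving $i$ to $G'$, or moving $j$ to $G$. Adding the two resulting inequalities gives
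\[ r^2\big(\beta''(|G|)+\beta''(|G'|)\big)\le2(x_i-x_j)\cdot(\bar x_G-\bar x_{G'})\ . \]
With $\ell=|x_i-x_j|$, part (a) then implies
\[ r^2\beta''(n)\le2\ell\,\big(\ell+3r\min(n,n_*)^{5/2}\big)\ . \]
This proves (b), where for the second claim we use $\beta''(n)\ge N^{-2}$ and $r\ge N^{-1}$.

For (c), since $\sum_{k\in G}(x_k-\bar x_G)=0$, we may subtract $\grad K(x_i-x_j)$ from each $\grad K(x_k-x_j)$. We then use (a) and the bound $|\grad K(x)-\grad K(y)|\le C|x-y|\min(|x|,|y|)^{-d}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stability}]
By (\ref{phi bound}), the pairs within a group contribute at most $C_1S/2$ to $H_t$, and the terms involving $\rho$ contribute at most $CN$. By Lemma \ref{groups} (b), the pairs in different groups contribute at most $CN^9$. By Lemma \ref{groups} (b) and (c), $\cE\le CN^{18}$. Hence $\cR_{t,u}\le N^{20}$.

The function $V_{u(t)}(\xi_t)$ is continuous, and between collisions it is a maximum of finitely many smooth functions. At almost every time, its derivative equals that of any function attaining the maximum. Since $r$ is nondecreasing and $\beta\ge0$,
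\[ \frac d{dt}V_{u(t)}(\xi_t)\ge\frac2N\sum_G\sum_{i\in G}\sum_{j=1}^N(x_i-\bar x_G)\cdot\grad K(x_i-x_j)\ge S-\cE\ , \]
where we symmetrized the terms with $j\in G$. Thus $\frac d{dt}(\Lambda_t-C_1V_{u(t)}(\xi_t))\le\cR_{t,u(t)}(\xi_t)$. We integrate between collisions and use continuity and $V\ge0$.
\end{proof}

\subsection{Consistency}

In this section $t$ is fixed, and all probabilities refer to $\QQ_t$. We use two facts about Poisson processes. The first is an inequality of Houdr\'e and Reynaud-Bouret \cite[Theorem 4.2]{HRB}, the Poisson version of an inequality of Gin\'e, Lata{\l}a, and Zinn \cite{GLZ}. It is stated there on an interval, to which $(\Rd\times\mathbb N,\Pi_t)$ is isomorphic as a measure space.

\begin{lemma}[double Poisson integrals]\label{ustat}
Let $g$ be bounded, symmetric, and zero on the diagonal. For $u>0$, with probability at least $1-Ce^{-u}$,
\[ \iint g\,d(\xi-\Pi_t)\,d(\xi-\Pi_t)\le C\big(\|g\|_2\,u^{1/2}+\||g|\|_{\mathrm{op}}\,u+\|g\|_{\infty,2}\,u^{3/2}+\|g\|_\infty\,u^2\big)\ . \]
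Here $C$ is universal, $\|g\|_2$ is the norm in $L^2(\Pi_t\otimes\Pi_t)$, $\||g|\|_{\mathrm{op}}$ is the norm of the operator on $L^2(\Pi_t)$ with kernel $|g|$, and $\|g\|_{\infty,2}=\sup_p\|g(p,\cdot)\|_{L^2(\Pi_t)}$.
\end{lemma}

The second fact is elementary. Suppose $Ns^d\le1$. Tile $\Rd$ by cubes of side $s$, and let $\mathcal A(s)$ be the family of concentric cubes of side $3s$. Every set of diameter less than $s$ lies in some $A\in\mathcal A(s)$. Let $n_A$ and $k_A$ be the numbers of particles and of clusters in $A$.

\begin{lemma}[local counts]\label{cubes}
For $j=1,2,3$,
\begin{align}\label{count}
\sum_{A\in\mathcal A(s)}\EE_{\QQ_t}\big[e^{2\kappa n_A}1_{k_A\ge j}\big]\le CN(Ns^d)^{j-1}\ .
\end{align}
If each $f_A\ge0$ depends only on the configuration in $A$, then
\begin{align}\label{holder}
\log\EE_{\QQ_t}e^{\sum_Af_A}\le\sum_A\EE_{\QQ_t}\big[e^{3^df_A}-1\big]\ .
\end{align}
\end{lemma}

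\begin{proof}
Let $\lambda_A=N\int_A\rho$, so that $\lambda_A\le CNs^d$ and $\sum_A\lambda_A=3^dN$. By Lemma \ref{profile} (b), the expectation in (\ref{count}) is at most $\sum_{k\ge j}(C\lambda_A)^k/k!\le C\lambda_A^j$. For (\ref{holder}), split $\mathcal A(s)$ into $3^d$ families of disjoint cubes, and use H\"older's inequality and independence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{consistency}]
Let $s_1=N^{-1.9/d}$ and $s_2=N^{-1.6/d}$. By Lemma \ref{groups} (a), every group has diameter less than $s_1$. Consequently
\[ V_u\le2W\ ,\qquad W:=r^2\sum_{A\in\mathcal A(s_1)}n_A\min(n_A,n_*)^5\ . \]
Let $\lambda=4C_1+1$. Since $r^2n_*^5\to0$, the term $f_A$ of $\lambda W$ satisfies
\[ e^{3^df_A}-1\le Cr^2e^{2\kappa n_A}1_{k_A\ge1} \]
for large $N$. By Lemma \ref{cubes} and $d\le4$,
\[ \log\EE_{\QQ_t}e^{\lambda W}\le CNr^2\le C\epsilon u\ . \]
We fix $\epsilon$ so that this is at most $u$, which proves the first claim. From now on, constants may depend on $\epsilon$.

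Next, we claim that the following hold with probability at least $1-Ce^{-4u}$:
\begin{enumerate}[(i)]
\item $W\le5u$;
\item $n_A\le Cu$ for all $A\in\mathcal A(s_2)$;
\item $\sum_{A\in\mathcal A(s_2)}n_A1_{k_A\ge3}\le Cu$;
\item $\sum_{A\in\mathcal A(s_1)}n_A1_{k_A\ge2}\le N^{0.2}$.
\end{enumerate}
Item (i) follows from the bound just proved. Item (ii) follows from (\ref{count}) with $j=1$ and $u\ge\log N$. For (iii) and (iv), apply (\ref{holder}) to $f_A=3^{-d}\,2\kappa n_A1_{k_A\ge j}$ and use Markov's inequality. The right side of (\ref{count}) is $CN^{-0.2}$ in the first case and $CN^{0.1}$ in the second.

Assume (i)--(iv) and $|\xi|=N$, and fix any maximizing partition. By (ii), all groups have at most $n_*$ particles. We will use that
\begin{align}\label{critical}
\frac{r^{2-d}}N=\frac1{\epsilon u}\quad\text{if }d=4\ ,\qquad \frac{r^{2-d}}N\le N^{-1/3}\quad\text{if }d\le3\ .
\end{align}

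We first bound $\cE$. Only groups containing two or more clusters contribute. Consider the pairs $(G,j)$ with $\mathrm{dist}(x_j,G)\le s_2/2$. Then $G$ and $x_j$ lie in a cube $A\in\mathcal A(s_2)$ with $k_A\ge3$, so by (iii) there are at most $Cu^2$ such pairs. By Lemma \ref{groups} and (\ref{critical}), each contributes at most
\[ C\,\frac{r^{2-d}}N\,|G|^{6-3d/2}\le\frac Cu\ . \]
For the remaining pairs, we apply (ii) on dyadic shells up to distance one, and the bound $|\xi|=N$ beyond that distance. For each $G$, this gives
\[ \frac1N\sum_{j:\ \mathrm{dist}(x_j,G)>s_2/2}\mathrm{dist}(x_j,G)^{-d}\le1+\frac{Cu\log N}{Ns_2^d}\le CN^{0.6}\,u\log N\ . \]
By (iv), at most $N^{0.2}$ groups contribute. Since $r^2\le Cu/N$, these pairs add at most $CN^{-0.2}n_*^6u^2\log N\le1$. Thus $\cE\le Cu$.

We now bound $H_t$. Define kernels on $\Rd\times\mathbb N$ by
\[ \Phi\big((x,n),(y,n')\big)=\frac{nn'}N\varphi_t(x,y)\ ,\qquad g=\Phi\ 1_{\{n,n'\le n_*,\ |x-y|\ge r\max(n,n')/8\}}\ . \]
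Then $H_t=\frac12\iint\Phi\,d(\xi-\Pi_t)\,d(\xi-\Pi_t)$. By Lemma \ref{groups} (b), $\Phi-g$ vanishes on pairs of clusters in different groups. So (\ref{phi bound}) gives
\[ \iint|\Phi-g|\,d\xi\,d\xi\le C_1S\ . \]
By (\ref{phi bound}) and Lemma \ref{profile} (b),
\[ \int|\Phi-g|\big((x,n),\cdot\big)\,d\Pi_t\le\begin{cases}Cr^2n^3&\text{if }n\le n_*\ ,\\ Cn&\text{if }n>n_*\ .\end{cases} \]
The integral of this bound against $\xi$ is at most $CW\le Cu$. Its integral against $\Pi_t$ is at most $CNr^2+CNe^{-\kappa n_*}\le Cu$. Hence
\[ H_t\le C_1S+Cu+\frac12\iint g\,d(\xi-\Pi_t)\,d(\xi-\Pi_t)\ . \]

It remains to apply Lemma \ref{ustat} to $g$, which is deterministic. By (\ref{phi bound}), (\ref{critical}), and Lemma \ref{profile} (b),
\[ \|g\|_\infty\le\frac Cu\ ,\qquad \|g\|_2^2\le C\log N\ ,\qquad \|g\|_{\infty,2}^2\le\frac{Cn_*^2\log N}N\ . \]
For the last two bounds, we used that $\int_{|x-y|\ge r/8}|x-y|^{4-2d}\rho(y)\,dy\le C\log N$ for $d\le4$. Moreover,
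\[ \int|g|\big((x,n),(y,n')\big)\,n'\,d\Pi_t(y,n')\le Cn\ , \]
so Schur's test gives $\||g|\|_{\mathrm{op}}\le C$. By Lemma \ref{ustat} with $4u$ in place of $u$, the double integral of $g$ is at most $Cu$ outside an event of probability $Ce^{-4u}$. Altogether $H_t-C_1S+C_1\cE\le C_2u$, as claimed.
\end{proof}

\section{Conclusion}\label{conclusion}

We have shown that sticky Newtonian particles obey an exact volume formula, and we have used it to identify their microscopic state before blowup. The clusters behave like a Poisson process with Borel distributed sizes, and their mass density solves the aggregation equation. Three questions seem natural.

The first concerns general data in dimension $d\ge5$. Heuristically, the fluctuations of $\Lambda_t$ then grow like a power of $N$, and (\ref{transfer}) no longer excludes long chains of closely spaced particles. Such chains should be very unstable, but our argument does not use this. Concavity avoids the difficulty because it gives their contribution to $\Lambda_t$ a favorable sign.

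The second concerns times $t\ge T^*$. Formula (\ref{borel}) suggests that a macroscopic amount of mass then condenses into large clusters. Theorem \ref{volume} holds for all times and may help to decide which weak measure solution, if any, the particles select.

The third concerns the blob method of \cite{CB} with a blob size much smaller than $N^{-1/d}$. We expect its tightly bound clumps to follow (\ref{borel}) as well. The regularized flow does not preserve volume, however, so this would require a substitute for Theorem \ref{volume}.

\section{Appendix}

\subsection{Proof of well-posedness}\label{wp proof}

\begin{proof}[Proof of Lemma \ref{wp}]
While the clusters are distinct, they solve a smooth system of ODEs. Suppose its maximal time of existence $t_*$ is finite. For convex $f\in C^1$,
\[ \frac d{dt}\sum_if(x_i)=-\frac1{2N}\sum_{i,j}\big(\grad f(x_i)-\grad f(x_j)\big)\cdot\grad K(x_i-x_j)\le0\ . \]
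Taking $f=|x|^2$ shows that the particles stay bounded. Every $C_c^2$ function is a difference of two convex $C^1$ functions, so the empirical measure converges weakly as $t\uparrow t_*$. The limit has at most $N$ atoms. The limit points of each path $x_i$ form a connected subset of these atoms, so each path converges. By maximality, some clusters have the same limit. We merge them and restart, which can happen at most $N-1$ times. Each step of the construction is forced, so the solution is unique.
\end{proof}

\subsection{Properties of the limiting densities}\label{profile proof}

\begin{proof}[Proof of Lemma \ref{profile}]
Let $\theta=tc$, so that $\theta\le T/T^*<1$.

(a) The Borel distribution with parameter $\theta<1$ has total mass one and mean $1/(1-\theta)$. By (\ref{lagr}), this gives the first two identities, and $\int c\,dx=\int\rho_0(1-t\rho_0)\,d\alpha$.

(b) Since $n!\ge(n/e)^n$, we have $c_n\le ec\,(\theta e^{1-\theta})^{n-1}$. Here $c\le\rho$, and $\theta e^{1-\theta}$ is bounded away from one.

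(c) We have $\log z=(-U-te^{-U})\circ X^{-t}$. Since $\rho$ is Schwartz, $v$ and $Dv$ are bounded and $|D^2v|\le C/(1+|x|)$. Hence
\[ |X^{-t}(x)-x|+|DX^{-t}(x)-I|+(1+|x|)\,|D^2X^{-t}(x)|\le Ct\ . \]
As $|\grad U|\le C(1+|x|)$, it follows that $D^2\log z=-D^2U\circ X^{-t}+O(t)$ uniformly. This proves (c) and the second claim in (e).

(d) For $t>0$, $(\partial_t+v\cdot\grad)c_n=(n-1)c_n/t-ncc_n$. By (\ref{abel}), the first term equals $\frac n2\sum_{j+k=n}c_jc_k$. Now use $\grad\cdot v=-\rho$ and (a).

(e) Suppose $U$ is radial and convex. Write $a=|\alpha|$ and $s=|X^t(\alpha)|$, and let $m(a)$ be the average of $\rho_0$ over the ball of radius $a$, which is nonincreasing in $a$. By (\ref{lagr}),
\[ s^{d-1}\,ds=(1-t\rho_0(a))\,a^{d-1}\,da\ ,\qquad s^d=a^d(1-tm(a))\ . \]
Therefore
\[ -\partial_s\log z=(1-t\rho_0(a))\,U'(a)\,\frac{da}{ds}=U'(a)\,\big(1-tm(a)\big)^{(d-1)/d}\ . \]
This is nonnegative and nondecreasing, so $\log z(\cdot,t)$ is concave.
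\end{proof}

\end{document}
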